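\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Convergent Birkhoff normal forms]{Convergent Birkhoff normal forms of elliptic periodic orbits and equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37J40}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\mean}[1]{\langle #1\rangle}

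\begin{document}
\maketitle

\section{Introduction}

Let $(x,y)$ be the standard symplectic coordinates of $\rr^{2n}$, $n\geq2$, and put
$$
z_j=\frac{x_j+iy_j}{\sqrt2},\quad w_j=\frac{x_j-iy_j}{\sqrt2},\quad I_j=z_jw_j,\quad z'=(z_j,w_j)_{j\geq2}.
$$
We consider a real analytic function $h$ near an invariant set $\gamma$ of one of two kinds.
\begin{itemize}
\item[(E)] $\gamma$ is the origin, $I^0=0$, and $h=\omega\cdot I+O(3)$.
\item[(P)] $\gamma$ is the circle $\{I_1=1,\ z'=0\}$, $I^0=(1,0,\dots,0)$, and
$$h=h_1(I_1)+\sum_{j\geq2}h_j(I_1)I_j+O(|z'|^3).$$
Here we put $\omega=(h_1'(1),h_2(1),\dots,h_n(1))$.
\end{itemize}
We always assume that $\omega$ is \emph{non-resonant}, that is, $k\cdot\omega\neq0$ for $0\neq k\in\zz^n$. Every non-resonant elliptic periodic orbit can be put in the form (P), by continuing it to a cylinder of periodic orbits and applying Floquet's theorem along the cylinder. In both cases a formal symplectic transformation along $\gamma$ takes $h$ to its \emph{Birkhoff normal form}
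$$
N(I)=N(I^0)+\omega\cdot(I-I^0)+\tfrac12(I-I^0)\cdot A(I-I^0)+\cdots,
$$
a formal power series that does not depend on the transformation. The symmetric matrix $A$ is the \emph{torsion}.

Siegel~\cite{Si} proved that the normalizing transformations diverge in general, and Eliasson~\cite{El} asked about the series $N$ itself. P\'erez-Marco~\cite{PM} showed that, for a given quadratic part, $N$ either always converges or generically diverges. Gong~\cite{Go} found the first divergent normal forms, for certain Liouville frequencies. Krikorian~\cite{Kr} (for maps) and Fayad~\cite{Fa} (for flows) then showed that divergence is generic for every non-resonant frequency.

These results do not tell which functions have a divergent normal form. One would like to know whether non-integrability is the only cause, so that the convergence of $N$ forces that of a normalizing transformation. This is asked for Diophantine equilibria in \cite[Question 29]{FK} and, with $N$ non-degenerate, in \cite[Question C]{Kr}. For invariant tori it is conjectured by de la Llave and Saprykina~\cite{LS}.

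To state our result, let $D(i_0,\dots,i_r;j_1,\dots,j_r)$ be the determinant with rows $(\omega_i,A_{ij_1},\dots,A_{ij_r})$, $i=i_0,\dots,i_r$. We call the torsion \emph{non-degenerate} if
\begin{equation}\label{nd}
\begin{aligned}
&D(1,\dots,r+1;1,\dots,r)\neq0&&(1\leq r<n),\\
&D(1,l;1)\neq0&&(2\leq l<n),\\
&D(1,\dots,n;1,\dots,\widehat{\jmath},\dots,n)\neq0&&(2\leq j\leq n).
\end{aligned}
\end{equation}
Every invertible diagonal matrix, of any signature, satisfies \eqref{nd}. Hence for each $\omega$ the condition excludes only a proper algebraic set of matrices $A$. For $n=2$ it reads $\omega_1A_{21}\neq\omega_2A_{11}$.

\begin{thm}\label{main}
Let $n\geq2$, and let $\gamma$ be a non-resonant elliptic periodic orbit or equilibrium of a real analytic function $h$, with non-degenerate torsion. If the Birkhoff normal form $N$ converges, then there is a real analytic symplectic diffeomorphism $\Phi$ near $\gamma$, fixing the points of $\gamma$, such that $h\circ\Phi=N(I)$.
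\end{thm}

No arithmetic condition on $\omega$ and no convexity is assumed. Since $I_1,\dots,I_n$ become first integrals, $\gamma$ is Lyapunov stable whenever $N$ converges (orbitally so in case (P)). Ito~\cite{It} proved that a non-resonant equilibrium with $n$ functionally independent commuting analytic integrals has a convergent normalization; see also Zung~\cite{Zu}. Thus we obtain the following.

\begin{cor}
At a non-resonant elliptic equilibrium with non-degenerate torsion, the Birkhoff normal form of $h$ converges if and only if $h$ is analytically integrable.
\end{cor}

Ellipticity cannot be dropped from the theorem; see Remark~\ref{hyp}. In case (P) the series $N$ depends on the action $I_1$ of the orbit, so the hypothesis involves all nearby energy levels. We do not settle the corresponding questions for a single symplectic map, for tori of dimension two or more, or for degenerate torsion.

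Earlier results in this direction concern special normal forms or give weaker conclusions. Bruno~\cite{Br1}, \cite{Br2} and R\"ussmann~\cite{Ru} obtained a convergent normalization when $N$ is a function of $\omega\cdot I$ and $\omega$ satisfies an arithmetic condition. De la Llave and Saprykina~\cite{LS} treated tori of zero frequency for which $N$ is a function of its quadratic part. For planar twist maps, Krikorian~\cite{Kr} showed that the convergence of $N$ makes the complement of the invariant curves unusually small. On the other hand, Farr\'e and Fayad~\cite{FF} constructed unstable Diophantine tori with a convergent, degenerate normal form.

The proof follows the poles that the small divisors create in the normal form. The role of such poles was stressed by Garay and van Straten~\cite{GS}, and Fayad's examples~\cite{Fa} use them. If $N$ converges, the normal form has no poles. We deduce that the normalizing transformation has none at suitable real resonant tori, using a theorem of Duistermaat and van der Kallen~\cite{DK}. When $n\geq3$ there are also resonances that meet the family of periodic orbits only at complex points. We reach these by normalizing $h$ along the faces $\{z_j=w_j=0,\ j>r\}$, one dimension at a time. Each step is a rapidly convergent iteration as in \cite{Ru}. As in \cite{LS}, the linearized equation is first solved formally and then estimated.

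\section{Formal normalizations}

We use the bracket $\{f,g\}=\sum(f_{w_j}g_{z_j}-f_{z_j}g_{w_j})$, a constant multiple of the usual one. For $k\in\zz^n$ write $k=k^+-k^-$, $|k|=\sum|k_j|$ and $Z_k=z^{k^+}w^{k^-}=z^kI^{k^-}$. All our series have the form $f=\sum_kZ_kF_k(I)$. We call $Z_kF_k$ the $k$-th \emph{mode} of $f$, and $\mean f=F_0$ its \emph{mean}. Brackets are computed from
\begin{equation}\label{br}
\{Fz^k,Gz^l\}=\bigl((l\cdot\nabla F)G-F(k\cdot\nabla G)\bigr)z^{k+l}.
\end{equation}
From now on $N$ is convergent, and
$$\nu=\nabla N,\qquad \ell_k=k\cdot\nu,\qquad\text{so that}\qquad\{N,Z_kF\}=\ell_kZ_kF.$$
The series $f$ is \emph{real} if $F_{-k}=\overline F_k$, the bar acting on coefficients. We call $\chi$ \emph{imaginary} if $i\chi$ is real. Then $e^{\ad\chi}$ preserves reality, and for holomorphic $\chi$ it is composition with the real symplectic time-one map of $\chi$.

We shall work in several Poisson algebras of such series. Each is complete for an order function $v$ that is compatible with the splitting into modes and satisfies
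$$v(fg)\geq v(f)+v(g),\quad v(\{f,g\})\geq v(f)+v(g)-1,\quad v(\{N,f\})\geq v(f).$$
Let $\Lambda$ be a subgroup of $\zz^n$ and $\Pi$ the projection onto the modes in $\Lambda$. Suppose that the operation
$$f\mapsto f/\ell=\sum_{k\notin\Lambda}Z_kF_k/\ell_k$$
is defined in the algebra and lowers $v$ by at most $\epsilon$, where $\epsilon=0$ or $1$.

\begin{lemma}\label{nf}
If $v(f)\geq\frac32+\epsilon$, there is a unique pair $(\chi,B)$ with
$$e^{\ad\chi}(N+f)=N+B,\quad v(\chi)\geq\tfrac32,\quad\Pi\chi=0,\quad\Pi B=B.$$
One has $v(B-\Pi f)\geq2v(f)-1-\epsilon$. If $f$ is real, then $\chi$ is imaginary.

For $\Lambda=0$ denote this pair by $(\chi(f),B(f))$. If $v(\psi)\geq\frac32$ and $e^{\ad\psi}(N+f)=N+B'$ with $B'$ a mean, then $B'=B(f)$. Moreover, $\chi(f)$ lies in every closed Lie subalgebra that contains $\psi$ and is stable under taking means.
\end{lemma}

\begin{proof}
Put $\phi=\{N,\chi\}$, so that $\chi=\phi/\ell$. The equation becomes
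\begin{equation}\label{fp}
\phi+B=f+\sum_{j\geq1}(\ad\chi)^j\Bigl(\frac f{j!}-\frac\phi{(j+1)!}\Bigr).
\end{equation}
Every solution has $v(\phi)\geq v(f)$. On the set of such $\phi$, the right side raises the order of differences by at least $\frac12$. So \eqref{fp} has a unique solution, found by iteration, and the first assertions follow.

Let $*$ be the Campbell--Hausdorff product. Iteration of $a=-\mean{a*\psi-a}$ gives a mean $a$, in the given subalgebra, with $\mean{a*\psi}=0$. Since $e^{\ad a}$ fixes $N+B'$, uniqueness gives $\chi(f)=a*\psi$ and $B(f)=B'$.
\end{proof}

Thus $B(f)$ is invariant under the conjugations $e^{\ad\psi}$. By uniqueness, $\chi(f)$ and $B(f)$ are also compatible with the natural maps between our algebras.

The \emph{formal algebra at $\gamma$} is $\cc[[z,w]]$ in case (E), with $v$ equal to half the order. In case (P) it is the algebra $\cF_{I^0}$ defined below. The hypothesis of the theorem says that $B(h-N)=0$ in this algebra.

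\section{Real resonant tori}

Let $S$ be a proper subset of $\{1,\dots,n\}$ containing $1$, and let $E_S=\{I\colon I_j=0,\ j\notin S\}$. Write $z''=(z_j,w_j)_{j\notin S}$, and define $I''$, $k''$ likewise. Fix a real point $p\in E_S$ near $I^0$ with $p_j\neq0$ for $j\in S$. Put
$$\tau=(I_j-p_j)_{j\in S},\qquad\cO=\cc[[\tau,I'']],\qquad\Lambda=\{k\colon\ell_k(p)=0\}.$$

Let $\cF_p$ consist of the series $\sum Z_kF_k$, $F_k\in\cO$, with the following decay. For fixed $k''$, each Taylor coefficient of $F_k$, multiplied by $\prod_{j\in S}|p_j|^{|k_j|/2}$, decays faster than any power of $|k|$. Let $\cF_p'$ consist of the formal series in $z''$ whose terms of each degree lie in $\cF_p$ after multiplication by a non-zero element of $\cc[[\tau]]$. In both algebras $v_0$ denotes half the order in $z''$. Throughout this section we assume:
\begin{itemize}
\item[(i)] for each $k''$, all but finitely many $k$ satisfy $|\ell_k(p)|\geq|k|^{-2}$;
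\item[(ii)] $|k''|\geq5$ for all non-zero $k\in\Lambda$;
\item[(iii)] for each $j\notin S$, the vectors $\nu(p)$ and $\partial_i\nu(p)$, $i\neq j$, span $\rr^n$.
\end{itemize}
Since $\ell_k(I^0)\neq0$ for $k\neq0$, no such $\ell_k$ vanishes identically on $E_S$. By (i), Lemma~\ref{nf} applies with $\epsilon=0$ to $\cF'_p$ with the subgroup $0$, and to $\cF_p$ with the subgroup $\Lambda$.

For $0\neq k\in\Lambda$ let $L_k$ be the linear part of $\ell_k$ at $p$. By (iii), $L_k\neq0$ and $L_k$ is not a multiple of any $I_j$, $j\notin S$. Also by (iii), $L_k$ and $L_l$ are proportional only if $k$ and $l$ are.

Put $K=\cO[1/\ell_k\colon0\neq k\in\Lambda]$. For $0\leq\sigma\leq1$ let $v_\sigma$ be the valuation of $K$ that gives weight $\sigma$ to the $\tau_j$ and weight $1$ to the $I_j$, $j\notin S$. Extend it to $\bigoplus_{k\in\Lambda}Z_kK$ by $v_\sigma(Z_k)=|k''|/2$. Let $\cK_1$ be the completion of this algebra for $v_1$, and $\cK$ its completion for $v_*=\inf_\sigma v_\sigma$. If $e_k$ is the order of $\ell_k(\tau,0)$, then $L_k\neq0$ gives
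\begin{equation}\label{vl}
v_\sigma(\ell_k)=\min(e_k\sigma,1).
\end{equation}
Hence Lemma~\ref{nf} applies to $\cK$ and $\cK_1$ with $\epsilon=1$.

We call $f\in\cF_p$ \emph{reduced} if its modes lie in $\Lambda$, $v_0(f)\geq\frac52$, and $B(f)=0$ in $\cF_p'$. By (i), a reduced series has finitely many modes of each degree in $z''$. So it belongs to $\cK$, and $v_*(f)\geq\frac52$.

The concavity argument in the next lemma is borrowed from non-archimedean function theory.

\begin{lemma}\label{kr}
If $f$ is reduced, then $B(f)=0$ in $\cK_1$.
\end{lemma}

\begin{proof}
Let $B=B(f)\in\cK$. Expanding in powers of $I''$ maps $\cK$ to $\cF'_p$ and preserves $v_0$. Hence $v_0(B)=\infty$. For each $M\geq0$ choose $B_M\in K$ with $v_*(B-B_M)\geq M$. Then $v_*(B_M)\geq0$.

The series $\ell_k(\tau,0)$ lie in a finite-dimensional space, so the $e_k$ take finitely many values. The points $1/e_k$ cut $[0,1]$ into finitely many intervals. On each of them $\sigma\mapsto v_\sigma(B_M)$ is continuous and concave, because the valuation of the numerator is concave and that of the denominator is affine by \eqref{vl}.

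Let $[\sigma_0,\sigma_1]$ be one of these intervals, and suppose that $v_{\sigma_0}(B)=\infty$. Then $v_{\sigma_0}(B_M)\geq M$, and concavity gives
$$v_\sigma(B_M)\geq M(\sigma_1-\sigma)/(\sigma_1-\sigma_0).$$
So $v_\sigma(B)=\infty$ for $\sigma_0\leq\sigma<\sigma_1$. For these $\sigma$ we therefore have $v_\sigma(B_M)\geq M$, and by continuity this holds at $\sigma_1$ too. Thus $v_{\sigma_1}(B)=\infty$. By induction $v_1(B)=\infty$.
\end{proof}

We now use the theorem of Duistermaat and van der Kallen~\cite{DK}: \emph{if $g$ is a complex Laurent polynomial in several variables and the constant term $\CT(g^q)$ vanishes for every $q\geq1$, then $0$ is not in the convex hull of the exponents of $g$.}

\begin{lemma}\label{dv}
Let $f\neq0$ be real and reduced. Let $\mu=v_1(f)$, and let $\sum Z_kP_k$ be the part of $f$ of weight $\mu$, so that the $P_k$ are homogeneous polynomials in $(\tau,I'')$. Then $P_0=0$, and $L_k$ divides $P_k$ for every $k\neq0$.
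\end{lemma}

\begin{proof}
Write $v=v_1$. We have $\mu\in\frac12\zz$ and $2\mu-2\geq\mu+\frac12$. Lemmas~\ref{nf} and~\ref{kr} give $v(\mean f)\geq2\mu-2$, so $P_0=0$. Suppose that $k\in\Lambda$ is primitive and that $L=L_k$ does not divide $P_{j_0k}$ for some $j_0\neq0$. Put $\lambda=\ell_k$, $\zeta=z^k$ and $\partial=k\cdot\nabla$.

\emph{Reduction to one angle.} Let $K^+=\cO[1/\ell_l\colon l\in\Lambda\setminus\zz k]$. We apply Lemma~\ref{nf} with the subgroup $\zz k$ in the completion of $\bigoplus Z_lK^+$. This conjugates $N+f$ to $N+g$, where $g=\sum_j\zeta^jg_j$ has coefficients in the completion of $K^+$. Up to terms of weight at least $\mu+\frac12$, the series $g$ equals
$$V=\sum_{j\neq0}\zeta^jV_j,\qquad V_j=P_{jk}\prod_{i\in S}p_i^{(jk_i)^-}\prod_{i\notin S}I_i^{(jk_i)^-}.$$
Here $v(\zeta)=\frac12\sum_{i\notin S}k_i$. By Lemma~\ref{kr}, $e^{\ad\chi}(N+g)=N$ for some $\chi\in\cK_1$ with modes in $\zz k$ and $v(\chi)\geq\frac32$.

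\emph{A residue identity.} Complete $K[\zeta^{\pm1},\xi^{\pm1}]$ with the weight $v(\xi)=\frac54$, and put $T(\zeta^jF)=\zeta^j\sum_a\xi^a\partial^aF/a!$. By \eqref{br}, $T$ carries the Poisson bracket to
$$[F,G]=F_\xi\,\zeta G_\zeta-\zeta F_\zeta\,G_\xi=(F\zeta G_\zeta)_\xi-\zeta(FG_\xi)_\zeta,$$
for which the elements of $K$ are constants. So the ring automorphism $\exp[T\chi,\cdot\,]$ preserves the coefficient of $\zeta^0\xi^{-1}$. It sends
$$T(N+g)-N=\lambda\xi+W,\qquad W=\sum_{a\geq2}\frac{\partial^aN}{a!}\xi^a+Tg,$$
to $TN-N=\lambda\xi+O(\xi^2)$. Since $v(W)\geq\frac52>v(\lambda\xi)$, both elements can be inverted by geometric series. Comparing the coefficients of $\zeta^0\xi^{-1}$ in their inverses, we get
\begin{equation}\label{res}
\sum_{q\geq1}(-\lambda)^{-q}\CT\bigl((W/\xi)^q\bigr)=0,
\end{equation}
where $\CT$ is taken in $(\zeta,\xi)$.

\emph{The leading terms.} Complete $L$ to a basis $(L,s)$ of the linear forms in $(\tau,I'')$, so that $\cO=\cc[[\lambda,s]]$. For $l\in\Lambda\setminus\zz k$ the series $\ell_l|_{\lambda=0}$ has order exactly one. Hence each $F\in K$ has a Laurent expansion $\sum F_b(s)\lambda^b$ with $v(F_b)\geq v(F)-b$, and no negative powers occur when $F\in K^+$. These expansions extend by continuity to the completions. Write $W=\sum W_{jab}(s)\zeta^j\xi^a\lambda^b$, with $a,b\geq0$.

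Let $n_a$ be the order of $\partial^aN|_{\lambda=0}$, and put
$$\beta=\max\Bigl\{1,\ \max_{a\geq2}\frac{\mu-n_a}a\Bigr\}\leq\frac\mu2,\qquad\beta'=\mu-\beta\geq\frac54.$$
Give the term $W_{jab}\zeta^j\xi^a\lambda^b$ the new weight $v(W_{jab}\zeta^j)+a\beta+b\beta'$. A term coming from $Tg$ has $v(W_{jab}\zeta^j)\geq\mu-a-b$. A term coming from $N$ has $a\geq2$ and $v(W_{0ab})\geq0$, and it has $v(W_{0a0})=n_a$. So every term has new weight at least $\mu+b/4$. The part of $W$ of new weight exactly $\mu$ is
$$
W_0=\begin{cases}\sum_j\zeta^jV_j|_{L=0}+P(\xi),&\beta>1,\\[2pt]
\sum_j\zeta^jV_j(\,\cdot+\xi k)|_{L=0}+P(\xi),&\beta=1.\end{cases}
$$
Here $P$ is a polynomial divisible by $\xi^2$, with coefficients polynomial in $s$, and $P\neq0$ if $\beta>1$.

Fix $q_0\geq1$ and take the coefficient of $\lambda^{-q_0}$ in \eqref{res}. Only the terms with $q\geq q_0$ contribute, and the $q$-th contribution has order at least $q_0\beta'+(q-q_0)/4$ in $s$. The part of order $q_0\beta'$ is therefore $\pm\CT((W_0/\xi)^{q_0})$. Hence these constant terms all vanish.

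Now fix a generic point of the hyperplane $L=0$. Since $L$ is real and $P_{-j_0k}=\overline P_{j_0k}$, and since $L$ is not a multiple of any $I_i$ with $i\notin S$, both $V_{j_0}$ and $V_{-j_0}$ are non-zero at this point. So $(\pm j_0,-1)$ are exponents of $W_0/\xi$. If $\beta>1$, there is also an exponent $(0,a-1)$ with $a\geq2$. If $\beta=1$, the product $V_{j_0}V_{-j_0}$ contains the factor $\prod_{i\notin S}I_i^{|j_0k_i|}$, so after the shift by $\xi k$ it has degree at least $|k''|\geq5$ in $\xi$. Then there are exponents $(j_0,a_1-1)$ and $(-j_0,a_2-1)$ with $a_1+a_2\geq5$. In both cases $0$ lies in the convex hull of the exponents. This contradicts the theorem of Duistermaat and van der Kallen.
\end{proof}

\begin{prop}\label{loc}
Assume {\rm(i)--(iii)}. Let $f\in\cF_p$ be real, with $v_0(f)\geq\frac32$. If $B(f)=0$ in $\cF'_p$, then $\chi(f)\in\cF_p$.
\end{prop}

\begin{proof}
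By the last part of Lemma~\ref{nf}, it suffices to conjugate $N+f$ to $N$ by some $e^{\ad\psi}$ with $\psi\in\cF_p$ and $v_0(\psi)\geq\frac32$.

We first remove the modes outside $\Lambda$ by Lemma~\ref{nf} in $\cF_p$. By (ii), the remaining terms of degree at most four in $z''$ are means. They vanish because $B(f)=0$. So we may assume that $f$ is real and reduced.

In the notation of Lemma~\ref{dv}, put $\chi=\sum_{k\neq0}Z_kP_k/L_k\in\cF_p$. It is imaginary, $v_1(\chi)=\mu-1$, and $v_0(\chi)\geq\frac52$ by (ii). Then $e^{\ad\chi}(N+f)=N+f_1$, where $f_1$ is real and reduced and $v_1(f_1)\geq\mu+\frac12$. Repeat this step. The Campbell--Hausdorff products of the generators converge coefficientwise to the required $\psi$.
\end{proof}

\section{Division by the small divisors}

Fix $0\leq r<n$, with $r\geq1$ in case (P). The real coordinates are no longer needed, and we now write
$$x=(z_j,w_j)_{j\leq r},\quad u=(z_{r+1},w_{r+1}),\quad y=(z_j,w_j)_{j>r+1},\quad J=(I_1,\dots,I_r).$$
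We identify $J$ with the point $I=(J,0)$. We choose small positive numbers $\rho,\eta,\delta$, in this order, and put $\rho_j(\theta)=(I^0_j)^{1/2}+\theta\rho$.

Call $k\neq0$ \emph{relevant} if $\sum_{j>r+1}|k_j|\leq2$. By the first line of \eqref{nd} for large $|k|$, and by non-resonance for the finitely many other $k$, the relevant $k$ satisfy
$$|\ell_k(I^0)|+\sum_{l\leq r}|\partial_l\ell_k(I^0)|\geq c|k|.$$
The functions $\ell_k/|k|$ are uniformly bounded near $I^0$. So for small $\delta$, and with a smaller $c$ independent of $\delta$, each relevant $k$ satisfies on the polydisc $|I_j-I_j^0|<3\delta$ one of the following:
\begin{equation}\label{alt}
\begin{aligned}
&\text{(a) }|\ell_k|\geq c|k|;\\
&\text{(b) for some $l\leq r$, }|\partial_l\ell_k(I^0)|\geq c|k|\text{ and }|\partial_l\ell_k-\partial_l\ell_k(I^0)|\leq\tfrac12|\partial_l\ell_k(I^0)|.
\end{aligned}
\end{equation}
In case (b), $\ell_k/|k|$ is uniformly bi-Lipschitz in $I_l$. Hence its reciprocal has the following property:
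\begin{equation}\label{avg}
\text{the average of $|k|/|\ell_k|$ over an $I_l$-disc of radius $\varepsilon$ is at most $C/\varepsilon$.}
\end{equation}

We need a domain in which every piece of a resonance contains a good real point. Put $X_1=I_1-I^0_1$ and $X_j=I_j/\eta$ for $2\leq j\leq r$. Define
$$\varphi(s)=s-\frac{s^2}{8\delta},\quad\Psi=\sum_{j\leq r}\varphi(|X_j|),\quad G=\{J\colon|X_j|<2\delta,\ \Psi<\delta\}.$$
On $[0,2\delta]$ we have $\frac12\leq\varphi'\leq1$ and $\varphi''=-1/(4\delta)$. We take $\delta$ so small that $|I_j|<\rho_j(\frac12)^2$ on $G$.

\begin{lemma}\label{pt}
Let $k$ be relevant, and let $Y$ be a component of the smooth hypersurface $\{\ell_k=0\}\cap G$. Then $Y$ contains a point $p$ as in Section~3, satisfying {\rm(i)--(iii)}, with $S=\{1\}$ or with $S=\{1,l\}$ and $2\leq l\leq r$.
\end{lemma}

\begin{proof}
Condition (iii) holds near $I^0$ by the third line of \eqref{nd}. The function $\Psi$ attains its minimum on $Y$ at some point $X^*$, and $X^*\neq0$ by non-resonance. Let $b_i=|\partial\ell_k/\partial X_i(X^*)|$ and $b=\max b_i$. Then $b\geq c\eta|k|$.

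There is an index $l$ with $X^*_l\neq0$ and $b_l\geq b/2$. This is clear if $b$ is attained at a non-zero coordinate. Otherwise take any $l$ with $X_l^*\neq0$, decrease $|X_l|$ by $s$, and stay on $Y$ by moving the coordinate at which $b$ is attained. This changes $\Psi$ by at most $-s/2+sb_l/b+O(s^2)$, so $b_l\geq b/2$.

Suppose that $X^*_i\neq0$ for another index $i$. Rotate the coordinates so that $X_i^*,X_l^*>0$, freeze the others, and solve $\ell_k=0$ as $X_l=g(X_i)$. Then $|g''|\leq C$ at $X_i^*$, with $C$ independent of $\delta$. Minimality in the imaginary direction of $X_i$ shows that $g'(X_i^*)$ is real. In the real direction the second derivative of $\Psi$ is then at most $-1/(4\delta)+C<0$, which is impossible.

So $X^*$ lies on the $l$-th coordinate line. Since $b_l\geq c\eta|k|/2$, the real function $\ell_k$ is injective on the disc $|X_l|<2\delta$ of this line. Hence $X^*$ is real.

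If $l=1$, let $p$ be this point. Then (i) follows from $\nu_1\neq0$, and (ii) follows from non-resonance when $\delta$ is small.

Let $l\geq2$, $S=\{1,l\}$ and $\Theta=\nu_l/\nu_1$. Near $X^*$ the real points of $Y\cap E_S$ form a curve parametrized by $I_1$, with $|dI_l/dI_1|\leq3\eta$. The second line of \eqref{nd} gives $\partial_1\Theta(I^0)\neq0$. So for small $\eta$ the derivative $\Theta'$ along the curve is bounded away from $0$. For any $m\in\zz^n$, the derivative of $\ell_m/\nu_1$ along the curve is $m_l\Theta'+O(|m''|)$.

Fix $m''$. For large $|m_l|$, the inequality $|\ell_m|<|m|^{-2}$ can hold on the curve for only $O(|m_l|)$ values of $m_1$, each time on a set of length $O(|m_l|^{-3})$. By the Borel--Cantelli lemma, almost every point of the curve satisfies (i). If $m\neq0$, $|m''|\leq4$ and $\ell_m$ has a zero on the curve, then $|m_l|$ is large because $\delta$ is small. So these zeros are isolated. Hence almost every point of the curve also satisfies (ii) and has $p_1p_l\neq0$.
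\end{proof}

Put
$$\Omega=\{x\colon J\in G,\ |z_j|,|w_j|<\rho_j(2)\ \text{for }j\leq r\}.$$
Let $\cA$ be the algebra of formal series in $(u,y)$ with coefficients holomorphic on $\Omega$. By Cauchy's estimates, $\sum Z_kF_k$ lies in $\cA$ exactly when the following holds. For each monomial in $(u,y)$, the corresponding coefficients of the $F_k$ are holomorphic on $G$ and are $O(\prod_{j\leq r}\rho_j(\theta)^{-|k_j|})$, locally uniformly on $G$, for every $\theta<2$.

\begin{lemma}\label{tr}
Let $f\in\cA$ have order at least three in $(u,y)$, and let $B(f)=0$ in the formal algebra at $\gamma$. If $p$ is given by Lemma~\ref{pt}, then $B(f)=0$ in $\cF'_p$.
\end{lemma}

\begin{proof}
Let $U$ be a connected open set, relatively compact in $G\cap E_S$. We define an algebra $\cM(U)$ of formal series $\sum Z_kF_k$ in $z''$, with coefficients meromorphic on $U$. In each degree we require that, after multiplication by a finite product of the functions $\ell_m|_{E_S}$, the coefficients be holomorphic on $U$. We also require that each of their derivatives then be $O(\prod_{j\in S}\rho_j(\theta)^{-|k_j|})$, uniformly on $U$, for every $\theta<2$.

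This algebra contains $f$. Lemma~\ref{nf} applies to it with $v=v_0$ and $\epsilon=0$, provided that
\begin{equation}\label{dio}
\text{for each $k''$, }\inf_U|\ell_k|\geq c(k'')|k|^{-2}\text{ for all but finitely many $k$.}
\end{equation}

For $S=\{1\}$, \eqref{dio} always holds. Take for $U$ any disc centered at $I^0$ and relatively compact in $G\cap E_S$. The denominators do not vanish at $I^0$, so Taylor expansion there shows that $B(f)=0$ in $\cM(U)$. If $p\in U$, expansion at $p$ gives the assertion.

Now let $S=\{1,l\}$ and $\Theta=\nu_l/\nu_1$. Define a path $\Gamma$ from $p$ as follows. First add a small imaginary part to $I_1$. Then follow the level curve of $\Theta$ while $I_l$ shrinks radially to $0$. On this level curve $|dX_1/dX_l|\leq\frac14$ if $\eta$ is small, so $\Psi$ decreases and $\Gamma$ stays in $G$. The path ends at a point $q$ of the $I_1$-axis.

Let $U$ be a connected neighborhood of $\Gamma\setminus\{p\}$ on which $|\IM\Theta|\geq c|I-p|$. Fix $k''$. For large $|k_l|$ we have on $U$
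$$\Bigl|\IM\frac{\ell_k}{\nu_1}\Bigr|\geq\frac c2|k_l||I-p|,\qquad\Bigl|\frac{\ell_k}{\nu_1}(I)-\frac{\ell_k}{\nu_1}(p)\Bigr|\leq C|k_l||I-p|.$$
Hence $|\ell_k(I)|\geq c'|\ell_k(p)|$, and (i) gives \eqref{dio}. So $B(f)$ is defined in $\cM(U)$.

Expansion in $(z_l,w_l)$ maps $\cM(U)$ to the algebra of a small disc about $q$ in the $I_1$-axis. There $B(f)=0$ by the first case. Since $U$ is connected, $B(f)=0$ in $\cM(U)$. Finally, bounded derivatives of all orders have limits at $p$ along $\Gamma$. These limits define a homomorphism $\cM(U)\to\cF_p'$, and the lemma follows.
\end{proof}

Let $a$ and $b$ denote the degrees of a monomial in $u$ and in $y$. For $m\geq3$, let $\fb_m$ and $\fc_m$ be the ideals of series all of whose monomials satisfy, respectively,
$$\frac am+\frac b3\geq1\qquad\text{and}\qquad\frac am+\frac b3\geq\frac43.$$
Then $\fb_m\subset\fb_3=(u,y)^3$ and $\{\fb_m,\fb_m\}\subset\fc_m$. Also $\fc_m\subset\fb_{m'}$ for $m'\leq4m/3$.

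\begin{prop}\label{div}
Let $f\in\cA\cap\fb_m$ be real, and let $B(f)=0$ in the formal algebra at $\gamma$. Then $\mean f\in\fc_m$. Expand $f/\ell=\sum_{k\neq0}Z_kF_k/\ell_k$ in powers of $(u,y)$. The terms that have $b\leq2$ and are not in $\fc_m$ form an element of $\cA$.
\end{prop}

\begin{proof}
In the formal algebra at $\gamma$, and in each $\cF_p'$, the iteration \eqref{fp} stays in $\fb_m$. Therefore
\begin{equation}\label{cong}
\{N,\chi(f)\}+B(f)\equiv f\pmod{\fc_m}.
\end{equation}
Taking means at $\gamma$ gives $\mean f\in\fc_m$.

The terms in question have relevant $k$. Expand $F_k$, $\ell_k$ and $Q_k=F_k/\ell_k$ in powers of $(I_{r+1},\dots,I_n)$. Their coefficients satisfy
\begin{equation}\label{rec}
\ell_k(J)\,Q_{k,\alpha}=F_{k,\alpha}-\sum_{\alpha'<\alpha}\ell_{k,\alpha-\alpha'}Q_{k,\alpha'}.
\end{equation}
We argue by induction on $\alpha$, so the right side is holomorphic on $G$.

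Let $Y$ be a component of $\{\ell_k=0\}\cap G$, and take $p\in Y$ from Lemma~\ref{pt}. By Lemma~\ref{tr} and Proposition~\ref{loc}, $B(f)=0$ and $\chi(f)\in\cF_p$. By \eqref{cong}, the Taylor series at $p$ of the right side of \eqref{rec} is divisible by $\ell_k(J)$. So the right side vanishes on $Y$ near $p$, and hence on all of $Y$. Thus $Q_{k,\alpha}$ is holomorphic on $G$.

By \eqref{alt}, \eqref{avg} and the mean value inequality, $|kQ_{k,\alpha}|$ is bounded on a compact set by a constant times the maximum of the right side of \eqref{rec} on a larger compact set. The constant does not depend on $k$, and $\ell_{k,\alpha}=O(|k|)$. So the $Q_{k,\alpha}$ inherit the decay of the $F_{k,\alpha}$.
\end{proof}

\section{Proof of the theorem}

We keep the notation of Section~4. For $\frac12\leq\theta\leq1$ put
$$d_\theta(J)=(\theta\eta\delta/n)^2-\sum_{j\leq r}|I_j-I_j^0|^2.$$
The closed ball $\{d_\theta\geq0\}$ lies in $G$, and $d_\theta\leq1$. The next estimate loses nothing in the radius of convergence. The price is that it covers only nine tenths of the coefficients.

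\begin{lemma}\label{est}
There are constants $R_0,C>0$ with the following property. Let $R\leq R_0$, $d=d_\theta$, $M\geq4$ and $|c_0|\leq1$. Let $k$ be relevant and put $\ell(J,s)=\ell_k(J,c_0s^2,0)$. Let $F(J,s)$ be holomorphic with $|F|\leq1$ on $\{|s|<Rd(J)\}$. Write $F/\ell=\sum Q_a(J)s^a$, and assume that $Q_a$ is holomorphic on $\{d>0\}$ for $a<M$. Then
$$|Q_a|\leq C(M/d)^2(Rd)^{-a}\qquad\text{for }a\leq\tfrac9{10}M.$$
\end{lemma}

\begin{proof}
In case (a) of \eqref{alt} this is Cauchy's estimate. In case (b), freeze all coordinates of $J$ except $t=I_l$. If $R_0$ is small, the zeros of $\ell$ in our domain, if there are any, lie on a graph $t=\zeta(s)$. Here $\zeta$ is holomorphic for $|s|\leq R$ and $|\zeta'(s)|\leq C|s|$.

We first estimate $F$ on this graph. Put $e(s)=d(\zeta(s))$ and $\Sigma=\{s\colon|s|<Re(s)\}$, and suppose that $\Sigma$ is not empty. On its closure $|e(s)-e(0)|\leq CR^2e(s)^2$, so $e>0$ there and $0\in\Sigma$. The hypothesis on the $Q_a$ shows that $F(\zeta(s),s)=O(s^M)$.

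Put $g=\log(|s|/(Re))$, which is negative on $\Sigma$ and zero on its boundary. Since $|\nabla e|\leq C|s|$ and $|\Delta e|\leq C|s|^2$, on $\Sigma\setminus\{0\}$ we have $|\Delta g|\leq CR^2$ and $|\nabla g|\geq1/(2|s|)$. The function $\tilde g=g+(1-e^{2g})/20$, in which $e^{2g}$ denotes the exponential, therefore satisfies
$$\tilde g\leq\tfrac9{10}g,\qquad\Delta\tilde g\leq CR^2-\frac1{20R^2e(s)^2}<0.$$
So $\log|F(\zeta(s),s)|-M\tilde g$ is subharmonic on $\Sigma\setminus\{0\}$ and bounded above near $0$. The maximum principle gives
\begin{equation}\label{sch}
|F(\zeta(s),s)|\leq\Bigl(\frac{|s|}{R\,d(\zeta(s))}\Bigr)^{9M/10},\qquad s\in\Sigma.
\end{equation}

Now fix a point with $d=d_*>0$. Let $\mathcal D$ be the $t$-disc about it of radius $\varepsilon=d_*/M$, and put $R'=Rd_*(1-2/M)$. Then $R'<Rd$ on $\mathcal D$. For almost every $t\in\mathcal D$ the residue theorem gives
$$Q_a(t)=\frac1{2\pi i}\oint_{|s|=R'}\frac{F\,ds}{\ell\,s^{a+1}}-\sum_{\zeta(s)=t,\ |s|<R'}\frac F{\ell_s\,s^{a+1}}.$$
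We average the absolute values over $\mathcal D$. By \eqref{avg}, the integral contributes at most $C\varepsilon^{-1}R'^{-a}$. In the sum we change variables from $t$ to $s$; the Jacobian is $|\zeta'|^2$, and $|\ell_s|=|\ell_t\zeta'|$. By \eqref{sch}, $|F|\leq(|s|/R')^a$ at the zeros. So the sum contributes at most
$$\frac C{\varepsilon^2}\int_{|s|<R'}\frac{|\zeta'(s)|}{|s|R'^a}\,d{\rm Area}(s)\leq C\varepsilon^{-2}R'^{-a}.$$
The lemma follows from the mean value inequality and $(1-2/M)^{-a}\leq16$.
\end{proof}

We now complete the proof of the theorem. We show by induction on $r$ that, after a real analytic symplectic change of coordinates fixing the points of $\gamma$,
\begin{equation}\label{ind}
h-N\in(z_j,w_j\colon j>r)^3
\end{equation}
and the normal form is still $N$. This holds for $r=0$ in case (E) and for $r=1$ in case (P). For $r=n$ it is the theorem.

Assume \eqref{ind} for some $r<n$. Choose the constants of Section~4 so that $h$ is holomorphic near $\Omega\times\{0\}$. Then $f=h-N\in\cA\cap\fb_3$. We must conjugate $h$ to $N$ modulo $(y)^3=\bigcap_m\fb_m$.

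\emph{The formal step.} Suppose that $f\in\cA\cap\fb_m$. Put $m'=m+1$ if $m<12$, and $m'=\lfloor6m/5\rfloor$ otherwise. Let $\chi$ be the sum of the terms of $f/\ell$ that are not in $\fb_{m'}$. By Proposition~\ref{div}, $\chi\in\cA\cap\fb_m$. It is imaginary, it is a polynomial in $(u,y)$, and its order in $u$ is at least $m/3$. Since $\fc_m\subset\fb_{m'}$,
$$e^{\ad\chi}(N+f)-N\equiv f-\{N,\chi\}\equiv\mean f\equiv0\pmod{\fb_{m'}}.$$
The new Hamiltonian is real and has normal form $N$, so the step can be repeated.

The time-one map of $\chi$ is holomorphic near $\Omega\times\{0\}$ and is tangent to the identity along this set. After nine steps we may thus assume that $m=12$ and that $h$ and $N$ are holomorphic and bounded on $\mathcal U(1,R)$ for some $R\leq R_0$ and $\kappa>0$. Here, with maximum norms,
$$\mathcal U(\theta,R)=\{|z_j|,|w_j|<\rho_j(\theta)\ (j\leq r),\ |u|<Rd_\theta(J),\ |y|<\theta\kappa\}.$$
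Let $C_0=\sup|h|+\sup|N|$ on this set. The constants below do not depend on $m$, $\theta$, $R$ or $q$.

\emph{The estimate.} Suppose that $m\geq12$, $f\in\cA\cap\fb_m$, and $|f|\leq C_0$ on $\mathcal U(\theta,R)$. Fix a mode $k\neq0$ and a monomial $y^\alpha$ of degree $b\leq2$. The corresponding part of $f$ is $Z_{\bar k}F(J,u)y^\alpha$, where $\bar k=(k_1,\dots,k_r,0,\dots,0)$. By Cauchy's estimates,
$$|F|\leq C\prod_{j\leq r}\rho_j(\theta)^{-|k_j|}\qquad\text{for }|u|<Rd_\theta(J).$$

Modulo $\fc_m$, the corresponding part of $f/\ell$ is $Z_{\bar k}y^\alpha F/\ell_k(J,I_{r+1},0)$. Indeed, the dependence of $\ell_k$ on $y$ only produces terms with $b\geq3$, or with $b=2$ and $a\geq m$. By Proposition~\ref{div}, the coefficients of this quotient are holomorphic in all degrees $a<M=\lceil(4-b)m/3\rceil$. The terms kept in $\chi$ have
$$m/3\leq a<(3-b)m'/3\leq\tfrac25(3-b)m\leq\tfrac9{10}M.$$
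So Lemma~\ref{est} applies to them on every line $u=su_0$, $|u_0|=1$.

Put $\varepsilon=m^{-2}$ and let $0<q<1$. On $\mathcal U(\theta-\varepsilon/2,qR)$ we have $d_\theta\geq c\varepsilon$ and $|u|\leq qRd_\theta$. The sum over $\bar k$ costs a factor $C\varepsilon^{-r}$, and $a$ and $k_{r+1}$ each take $O(m)$ values. Hence
$$|\chi|\leq Cm^Cq^{m/3}\qquad\text{on }\mathcal U(\theta-\varepsilon/2,qR).$$
This set contains the $c\varepsilon qR$-neighborhood of $\mathcal U(\theta-\varepsilon,qR)$. By Cauchy's estimates, the time-one map of $\chi$ sends $\mathcal U(\theta-\varepsilon,qR)$ into $\mathcal U(\theta,R)$, provided that
$$C_1m^{C_1}q^{m/3-2}\leq R^2$$
for a suitable constant $C_1>1$. Since $m/3-2\geq m/6$, we may take
$$q=\Bigl(\frac{R^2}{C_1m^{C_1}}\Bigr)^{6/m}.$$
The new Hamiltonian is the old one composed with this map. So the new $f$ is again bounded by $C_0$ on $\mathcal U(\theta-\varepsilon,qR)$.

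\emph{Convergence.} Let $m_j,\theta_j,R_j$, $j\geq1$, be the successive parameters, starting from $m_1=12$ and $\theta_1=1$. The $m_j$ grow geometrically, and $\theta_j\geq1-\sum_{m\geq12}m^{-2}>\frac12$. Moreover
$$\log\frac1{R_{j+1}}=\Bigl(1+\frac{12}{m_j}\Bigr)\log\frac1{R_j}+O\Bigl(\frac{\log m_j}{m_j}\Bigr).$$
Hence $R_j$ decreases to some $R_\infty>0$.

The compositions of the time-one maps are uniformly bounded on the neighborhood $\mathcal U(\frac12,R_\infty)$ of $\gamma$. Each of their Taylor coefficients in $u$ is eventually constant, because the $j$-th generator has order at least $m_j/3$ in $u$. By Montel's theorem they converge near $\gamma$. The limit $\Phi$ is real and symplectic, and it is tangent to the identity along $u=y=0$. The function $h\circ\Phi$ has normal form $N$, and $h\circ\Phi-N\in(y)^3$. This is \eqref{ind} for $r+1$, and Theorem~\ref{main} is proved.\qed

\begin{remark}\label{hyp}
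The theorem fails at hyperbolic equilibria. Regard $(z,w)$ as real symplectic coordinates of $\rr^4$, and let $N(z_1w_1,z_2w_2)$ be convergent, with $\omega$ non-resonant and $\omega_1A_{21}\neq\omega_2A_{11}$. Choose $k^j\in\zz^2$ and $t_j\to0$ with $5\leq k^1_1<k_1^2<\cdots$ and $\ell_{k^j}(t_j,0)=0$. Put
$$h=N+\sum_jc_jZ_{k^j},\qquad c_j\in\{0,1\}.$$
Every mode produced by \eqref{fp} has $k_1>0$, so the normal form of $h$ is $N$.

If a normalizing transformation tangent to the identity converged, so would the formal integral $e^{-\ad\chi}I_1$, where $\chi=\chi(h-N)$. The coefficient of $Z_{k^j}$ in this integral, restricted to $I_2=0$, is meromorphic in $I_1$ on a fixed disc. It equals $c_jk_1^j/\ell_{k^j}(I_1,0)$ plus a function that depends only on $c_1,\dots,c_{j-1}$. We can therefore choose the $c_j$ successively so that the $j$-th coefficient has a pole at $t_j$. Then the integral diverges.
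\end{remark}

\end{document}
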